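\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{remark}[definition]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\mf}{\mathfrak}
\newcommand{\ve}{\varepsilon}
\newcommand{\GG}{\mathbf G}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\id}{id}

\begin{document}

\title[Critical regularity for time change rigidity]{The critical regularity for time change rigidity of horocyclic actions}
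\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ratner proved that all horocycle flows become isomorphic after measurable time changes, and that isomorphisms between H\"older time changes are algebraic. We show that the transition takes place at a logarithmic modulus of continuity $|\log r|^{-\beta}$, and we find the critical exponent for every abelian horocyclic $\R^n$-action on the quotient of a Chevalley group by its integer points. It equals $1/(h^\vee-1)$, where $h^\vee$ is the dual Coxeter number. Above it, all isomorphisms between time changes are algebraic. Below it, there are time changes with pure point spectrum. The exponent is $1$ for the modular surface and $1/(N-1)$ for $\SL_N(\R)/\SL_N(\Z)$. On compact quotients of arbitrary simple groups we prove rigidity under a Dini condition, and its failure for $\beta<1/\dim G$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
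\tableofcontents

\section{Introduction}

How much of a homogeneous space can be recovered from a unipotent action on it, if the action is known only up to a time change? For most unipotent flows on semisimple quotients the answer is everything. Lindenstrauss and Wei \cite{LW} proved that a Kakutani equivalence between two such flows comes from an affine map, unless both are loosely Kronecker. By Kanigowski, Vinhage and Wei \cite{KVW}, the exceptions are the flows generated by a horocyclic subgroup.

For horocycle flows the answer depends on the regularity of the time change, and two theorems of Ratner describe the extremes. By \cite{Ra78} these flows are loosely Kronecker. So after measurable time changes they are all isomorphic to each other and to flows with pure point spectrum \cite{Ka,ORW}, and continuous time changes already suffice \cite{OS}. By \cite{Ra86}, if the time changes are H\"older along the rotation subgroup, then every isomorphism comes from a conjugacy of the lattices. Artigiani, Flaminio and Ravotti \cite{AFR} extended this to smooth time changes on irreducible quotients of $\SL_2(\R)\times G'$.

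Kanigowski, Kunde, Vinhage and Wei \cite{KKVW26} recently carried the first theorem to higher rank: every ergodic abelian horocyclic action is loosely Kronecker. Ravotti and Wei \cite{RW} studied smooth conjugacies and directional restrictions of time changes of the first row action of $\SL_N(\R)$. We know of no version of Ratner's second theorem for general horocyclic $\R^n$-actions, and of no result that locates the boundary between the two theorems, even for flows. This paper provides both.

\subsection{Time changes of $\R^n$-actions}
We use the framework of \cite{FN} and \cite[\S\S2--3]{KKVW26}. Let $\alpha$ be a free ergodic $\R^n$-action on $(X,\mu)$. Let $\rho:X\times\R^n\to\R^n$ be a cocycle such that each $\rho(x,\cdot)$ is a $C^1$ diffeomorphism, with inverse $\tau(x,\cdot)$. We call $M(x)=D_v\rho(x,0)$ the \textbf{generator}. If $M$ and $M^{-1}$ are bounded, the action $\alpha^\tau_v(x)=\alpha_{\tau(x,v)}(x)$ is a \textbf{tempered time change} of $\alpha$. It preserves the normalization of $|\det M|\,\mu$. A \textbf{Kakutani equivalence} between two actions is a measurable isomorphism between tempered time changes of them.

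\begin{definition}
Suppose that $X$ is a metric space and $\omega$ is nondecreasing. A tempered time change has \textbf{modulus $\omega$} if $\|M(x)-M(y)\|\le\omega(d(x,y))$ for all $x,y$. It is a \textbf{$\log^\beta$ time change} if one can take $\omega(r)=O(|\log r|^{-\beta})$ as $r\to0$.
\end{definition}

\subsection{Horocyclic actions}
Let $G$ be a connected noncompact simple Lie group with finite center, and $\Gamma<G$ a lattice. Let $U\cong\R^n$ be an abelian horocyclic subgroup, that is, a nontrivial abelian group which is the full unstable subgroup of an $\R$-diagonalizable element. In this paper a \textbf{horocyclic action} is the action $x\mapsto u_vx$ of such a group on $X=G/\Gamma$, with its Haar probability measure $\mu$. The basic examples are
\begin{equation}\label{eq:example}
U=\left\{\begin{pmatrix}I_p&v\\0&I_{N-p}\end{pmatrix}\right\}\subset\SL_N(\R),\qquad 1\le p<N.
\end{equation}

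\begin{definition}
A Kakutani equivalence $\psi:X_1\to X_2$ between horocyclic actions is \textbf{algebraic} if
\[
\psi(x)=u_{w(x)}\Psi(x)\qquad\text{for a.e. }x,
\]
where $w:X_1\to\R^n$ is measurable and $\Psi$ is an affine isomorphism with $\Psi u_v=u_{Jv}\Psi$ for some $J\in\GL_n(\R)$.
\end{definition}

Here an affine isomorphism is a translation composed with the map induced by an isomorphism of pairs $(G_1,\Gamma_1)\to(G_2,\Gamma_2)$, after dividing by the finite kernels of the actions on $X_1$ and $X_2$. Our results are expressed through the integer
\[
\kappa=\kappa(G)=\tfrac12\min\{\dim\Ad(G)Y:\ Y\in\mf g\text{ nilpotent},\ Y\ne0\}\ \ge1 .
\]
For split groups $\kappa=h^\vee-1$, where $h^\vee$ is the dual Coxeter number \cite{Wa}.

\subsection{Statement of Results}

\subsubsection{The critical exponent}
The \textbf{solenoid action} is the action of $\R^n$ by translations on $\varprojlim\R^n/T\Z^n$, where $T$ runs over the positive integers. It has pure point spectrum $\Q^n$.

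\begin{theorem}\label{thm:main}
Let $\GG$ be a simply connected simple algebraic group which is split over $\Q$. Let $G=\GG(\R)$, let $\Gamma$ be commensurable with $\GG(\Z)$, and let $\alpha$ be a horocyclic action on $G/\Gamma$.
\begin{enumerate}[label=(\alph*)]
\item If $\beta>1/(h^\vee-1)$, then every isomorphism between a $\log^\beta$ time change of $\alpha$ and a $\log^\beta$ time change of any horocyclic action is algebraic.
\item If $\beta<1/(h^\vee-1)$, then $\alpha$ has a $\log^\beta$ time change isomorphic to the solenoid action. In particular, the actions given by the different choices of $\Gamma$ have isomorphic $\log^\beta$ time changes, and the conclusion of (a) fails.
\end{enumerate}
\end{theorem}

Thus the critical exponent is $1$ for the horocycle flow on the modular surface, and $1/(N-1)$ for all the actions \eqref{eq:example} on $\SL_N(\R)/\SL_N(\Z)$, whatever their rank.

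\subsubsection{Rigidity}
Part (a) is a case of a theorem about general lattices. We write $\inj(x)\le1$ for the injectivity radius at $x$.

\begin{theorem}\label{thm:rigid}
Consider horocyclic $\R^n$-actions on $X_1=G_1/\Gamma_1$ and $X_2=G_2/\Gamma_2$. Let $0<k\le\kappa(G_2)$ satisfy $\inj^{-k}\in L^1(X_2)$. If
\[
\int_0^1\omega(r)^k\,\frac{dr}r<\infty,
\]
then every isomorphism between time changes with modulus $\omega$ of the two actions is algebraic.
\end{theorem}

If $X_2$ is compact we may take $k=\kappa(G_2)$, so Dini continuity is always enough. For a hyperbolic surface of finite area any $k<1$ is allowed. For every lattice some $k>0$ is allowed, because the volume of the cusps decays exponentially \cite{KM99}.

\subsubsection{Flexibility on compact quotients}
The logarithmic scale is the right one for cocompact lattices as well.

\begin{theorem}\label{thm:compact}
If $G/\Gamma$ is compact and $\beta<1/\dim G$, then every horocyclic action on $G/\Gamma$ has a $\log^\beta$ time change isomorphic to the solenoid action.
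\end{theorem}

\begin{remark}
We do not decide the endpoint $\beta=1/(h^\vee-1)$ in Theorem~\ref{thm:main}. For cocompact lattices we only place the transition in the interval $[1/\dim G,1/\kappa]$.
\end{remark}

Both halves of Theorem~\ref{thm:main} come from one count. Suppose that two orbits are matched with distortion $\delta$. Rigidity rests on the bound that the matched blocks of a given dyadic size occupy a proportion at most about $\delta^\kappa$ of the orbit. For flexibility we show that this proportion is attained. Chance encounters only give $\delta^{\dim G}$. However, two orbits related by a suitable Hecke correspondence are $\delta$-close during cusp excursions of frequency $\delta^\kappa$, and any two orbits are joined, up to an error $\delta$, by $O(\log(1/\delta))$ such correspondences.

The use of blocks and of renormalization goes back to Ratner \cite{Ra86}, and is also central in \cite{LW}. Matching scale by scale is the nesting argument of \cite{ORW,Ra78}, and the common shift in Proposition~\ref{prop:compact} is taken from \cite[\S4]{KKVW26}. Our time changes are limits of coboundaries, in the spirit of Anosov and Katok \cite{AK}.

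\subsection*{Structure of the paper}
\S\ref{sec:prelim} collects facts on holonomy and equidistribution. In \S\ref{sec:rigid} we prove Theorem~\ref{thm:rigid}. In \S\ref{sec:match} we define the matching exponent of a horocyclic action and estimate it. In \S\ref{sec:construction} we turn matchings into time changes and deduce Theorems~\ref{thm:main} and~\ref{thm:compact}.

\section{Preliminaries}\label{sec:prelim}

Lebesgue measure on $\R^n$ is denoted by $m$, and $B_r$ is the ball of radius $r$ about $0$. The letters $c,C$ denote positive constants that may change from line to line.

\subsection{Holonomy}
Since $U$ is abelian, $\mf g=\mf u^-\oplus\mf l\oplus\mf u$, where the summands are the eigenspaces of some $\ad A_0$ with eigenvalues $-1,0,1$ \cite[Lemma 7.2]{KKVW22}. We identify $\mf u$ with $\R^n$ and put $u_v=\exp v$ and $a_r=\exp((\log r)A_0)$, so that $a_ru_va_r^{-1}=u_{rv}$. The representation of $\mf l$ on $\mf u$ is faithful: its kernel also kills the dual module $\mf u^-$, so it is a proper ideal of $\mf g$.

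Give $G$ a right invariant Riemannian metric. Let $\inj(x)$ be the largest $t\le1$ such that no $g\ne e$ with $d(g,e)<t$ fixes $x$. Then
\begin{equation}\label{eq:inj}
\inj(gx)\ge c\,\|\Ad g^{-1}\|^{-1}\inj(x).
\end{equation}

Let $P$ be the connected subgroup with Lie algebra $\mf l\oplus\mf u^-$. For $p=e^Ze^Y$, with $Z\in\mf l$ small and $Y\in\mf u^-$, we write $Z=Z(p)$, $Y=Y(p)$ and
\[
L(p)=\Ad(e^Z)|_{\mf u},\qquad\|p\|_r=\max(|Z|,\,r|Y|)=\|a_r^{-1}pa_r\|_1 .
\]
By faithfulness, $Z\mapsto\Ad(e^Z)|_{\mf u}$ is bi-Lipschitz near $0$. Every $g$ near $e$ can be written as $u_bp$ with $|b|,\|p\|_1\le Cd(g,e)$.

\begin{lemma}\label{lem:hol}
Let $r>0$, $\|p\|_r\le c$ and $|v|\le\sqrt n\,r$. There are $\sigma_p(v)\in\R^n$ and $p_v\in P$, analytic in $(p,v)$, with $\sigma_p(0)=0$ and
\[
u_{\sigma_p(v)}\,p=p_v\,u_v .
\]
They have the following properties.
\begin{enumerate}[label=(\roman*)]
\item $\|p_v\|_r\le C\|p\|_r$, $D\sigma_p(v)=L(p_v)$ and $\|D^2\sigma_p(v)\|\le C|Y(p)|$.
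\item $|Z(p_v)-Z(p)|+r|Y(p_v)|\le Cr|Y(p)|$.
\item If $Y(p)\neq0$, then for every matrix $A$ and every $\theta>0$,
\[
m\{v\in B_r:\|D\sigma_p(v)-A\|\le\theta\}\le C\Big(\frac{\theta}{r|Y(p)|}\Big)^{\kappa}r^n .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Conjugating by $a_r$, we may assume $r=1$. Define $\sigma_p(v)$ and $p_v$ by the decomposition $u_vpu_{-v}=u_{v-\sigma_p(v)}p_v$. Then $\sigma_p(v+w)=\sigma_p(v)+\sigma_{p_v}(w)$ and $D\sigma_p(0)=L(p)$. If $Y(p)=0$, then $p_v=p$ and $\sigma_p=L(p)$. This gives (i) and (ii).

For (iii), write $Y=Y(p)$. We have $\sigma_p=L(p)\sigma_{e^Y}$ and $\Ad(u_v)Y=Y+[v,Y]+\frac12[v,[v,Y]]$. Hence
\[
D\sigma_p(v)=L(p)\big(I+\ad[v,Y]|_{\mf u}+O(|Y|^2)\big),
\]
where the error is in the $C^1$ norm in $v$. The maps $\ad Y:\mf u\to\mf l$ and $\ad Y:\mf l\to\mf u^-$ are adjoint up to sign under the Killing form, and $\ad Y$ kills $\mf u^-$. So the first of them has rank $\frac12\dim\Ad(G)Y\ge\kappa$. By compactness of the unit sphere of $\mf u^-$, there is a $\kappa$-dimensional subspace $E\subset\R^n$ such that
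\[
\|D\sigma_p(v)-D\sigma_p(v')\|\ge c|Y|\,|v-v'|\qquad\text{whenever }v-v'\in E .
\]
Now apply Fubini's theorem along $E$.
\end{proof}

The next lemma says when two close encounters of a pair of orbits are related by holonomy.

\begin{lemma}\label{lem:lift}
There is $C_1$ with the following property. Suppose that $y'=py$ and $u_wy'=p'u_vy$, where $\|p\|_r,\|p'\|_r\le c$ and $|v|\le r$. Suppose that the four numbers
\[
|Z(p')-Z(p)|,\qquad r|Y(p)|,\qquad r|Y(p')|,\qquad r^{-1}|w-L(p)v|
\]
are at most $\lambda$, and that $\inj(a_r^{-1}y)\ge C_1\lambda$. Then $w=\sigma_p(v)$ and $p'=p_v$.
\end{lemma}

\begin{proof}
The element $g=p'^{-1}u_{w-\sigma_p(v)}p_v$ fixes $u_vy$. By Lemma~\ref{lem:hol}, $a_r^{-1}ga_r$ is within $C\lambda$ of $e$. It fixes $u_{v/r}a_r^{-1}y$, so it is trivial by \eqref{eq:inj}. Finally $U\cap P=\{e\}$.
\end{proof}

\subsection{Equidistribution and the deviation of a time change}
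By Moore's theorem, $U$ and each $a_r$ with $r\ne1$ act ergodically. We use two standard quantitative facts: exponential mixing, and effective equidistribution of expanding horospheres. See \cite[\S2.4]{KM96}, and \cite{KMi} for the dependence on the base point. There are $\gamma>0$ and $\ell$ such that for all $r\ge1$, $z\in X$, $f\in C_c^\infty(\R^n)$ and $\phi,\phi'\in C^\infty(X)$,
\begin{gather}
\Big|\int\phi(a_rx)\phi'(x)\,d\mu-\int\phi\int\phi'\Big|\le Cr^{-\gamma}\|\phi\|_{C^\ell}\|\phi'\|_{C^\ell},\label{eq:mix}\\
\Big|\int f(v)\phi(a_ru_vz)\,dv-\int f\int\phi\Big|\le C_f\,\inj(z)^{-C}\,r^{-\gamma}\|\phi\|_{C^\ell}.\label{eq:equi}
\end{gather}

\begin{definition}
Let $\ve$ be a positive nonincreasing function. A cocycle $\rho$ has \textbf{deviation $\ve$} if there is a matrix $J$ such that for a.e. $x$,
\[
|\rho(x,v)-Jv|\le\ve(|v|)\,|v|\qquad\text{for all sufficiently large }|v| .
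\]
\end{definition}

\begin{lemma}\label{lem:deviation}
The cocycle of a time change with modulus $\omega$ has deviation $\ve(R)=C(\omega(R^{-c})+R^{-c})$.
\end{lemma}

\begin{proof}
By \eqref{eq:inj}, the function $\log\inj(a_2^{-1}x)-\log\inj(x)$ is bounded. It is a coboundary, so its mean is zero. The ergodic theorem gives $\inj(a_r^{-1}x)=r^{-o(1)}$ for a.e. $x$.

Fix such an $x$ and a small $c>0$. Let $R$ be large and $r=R^{1-c}$. For $v\in B_R$, the point $z=a_r^{-1}u_vx$ has $\inj(z)\ge R^{-3c}$ by \eqref{eq:inj}. Let $f$ be a smooth probability density on $B_1$, and put $\bar\rho(v)=\int\rho(x,v+rw)f(w)\,dw$. Then $|\bar\rho(v)-\rho(x,v)|\le Cr$ and
\[
D\bar\rho(v)=\int M(a_ru_wz)f(w)\,dw .
\]
Smooth $M$ at scale $R^{-c}$ and apply \eqref{eq:equi}. With $J=\int M\,d\mu$ we get
\[
\|D\bar\rho(v)-J\|\le C\omega(R^{-c})+CR^{Cc}r^{-\gamma}.
\]
For small $c$ the last term is $O(R^{-c})$. Integrating along the segment from $0$ to $v$ finishes the proof.
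\end{proof}

\section{Rigidity of Kakutani equivalences with small deviation}\label{sec:rigid}

Let $\psi:X_1\to X_2$ be an isomorphism between tempered time changes with cocycles $\rho_1$ and $\rho_2$. On an invariant conull set,
\begin{equation}\label{eq:psi}
\psi(u_vx)=u_{\rho(x,v)}\psi(x),\qquad\rho(x,\cdot)=\rho_2(\psi(x),\cdot)^{-1}\circ\rho_1(x,\cdot).
\end{equation}
The maps $\rho(x,\cdot)$ are uniformly bi-Lipschitz, and $\psi_*\mu_1\le C\mu_2$. We prove the following statement, which requires no continuity.

\begin{theorem}\label{thm:deviation}
Let $0<k\le\kappa(G_2)$ satisfy $\inj^{-k}\in L^1(X_2)$. If $\rho$ has deviation $\ve$ with $\int_1^\infty\ve(r)^k\,dr/r<\infty$, then $\psi$ is algebraic.
\end{theorem}

If $\rho_1$ and $\rho_2$ have deviation $\ve(r)\to0$, then $\rho$ has deviation $C\ve(cr)$. So Theorem~\ref{thm:rigid} follows from Theorem~\ref{thm:deviation} and Lemma~\ref{lem:deviation}.

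The matrix $J$ is invertible because $\rho(x,\cdot)$ is bi-Lipschitz. We choose the identification of $\mf u_2$ with $\R^n$ so that $J=I$.

\subsection{Blocks of a fixed size}
In this subsection we work on $X=X_2$. Fix $\iota>0$ with $\mu\{\inj>\iota\}>0$. Let $\mathcal K(R_0)$ be the set of $z$ such that for every $r\ge R_0$ there is a power of two $\varrho\in[r^{5/8},r^{3/4}]$ with $\inj(a_\varrho^{-1}z)>\iota$. By the ergodic theorem, $\mu(\mathcal K(R_0))\to1$ as $R_0\to\infty$. Define also
\[
\Phi_r(z)=\sum_{i\ge0}2^{ik}\,\mathbf 1\big\{\inj(a_{2^{-i}r}^{-1}z)\le2^{-i}\big\}.
\]
The integral of $\Phi_r$ does not depend on $r$. It is finite because $\inj^{-k}\in L^1$.

\begin{proposition}\label{prop:block}
There is $\eta_0>0$ with the following property. Let $0<\eta\le\eta_0$ and $\Lambda,R_0\ge1$. Let $r$ be large in terms of these, and let $r^{-1/16}\le\theta\le\eta$. Let $z,z'\in X$, let $S\subset\R^n$ be a measurable set of diameter at most $r$, and let $h:S\to\R^n$ and $p:S\to P$ be measurable. Suppose that for all $s,s'\in S$:
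\begin{enumerate}[label=(\alph*)]
\item $u_sz\in\mathcal K(R_0)$ and $u_{h(s)}z'=p(s)u_sz$;
\item $\|p(s)\|_r\le\eta$ and $r|Y(p(s))|\ge\eta/2$;
\item $|h(s)-h(s')-A(s-s')|\le\theta|s-s'|+\Lambda r^{1/2}$, for a fixed matrix $A$ with $\|A-I\|\le\eta$.
\end{enumerate}
Then
\[
m(S)\le C_\eta\,\theta^k\int_{S+B_r}\Phi_r(u_sz)\,ds+r^{n-1/17}.
\]
\end{proposition}

\begin{proof}
For $s_0,s\in S$ we will apply Lemma~\ref{lem:lift} with
\[
y=u_{s_0}z,\quad y'=u_{h(s_0)}z',\quad v=s-s_0,\quad w=h(s)-h(s_0),\quad p=p(s_0),\quad p'=p(s).
\]
Let $S'=\{s\in S:\|L(p(s))-A\|>4\theta\}$ and $S''=S\setminus S'$.

\smallskip
\textbf{1. Points with the wrong slope.} Let $\varrho\in[r^{5/8},r^{3/4}]$ be a power of two, and let $s_0\in S'$ satisfy $\inj(a_\varrho^{-1}u_{s_0}z)>\iota$. For $s\in S\cap(s_0+B_\varrho)$, the four numbers of Lemma~\ref{lem:lift} at scale $\varrho$ are at most $C\eta$. If $\eta_0$ is small in terms of $\iota$, it follows that
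\[
h(s)-h(s_0)=\sigma_p(s-s_0).
\]
On $B_\varrho$ we have $\|D\sigma_p-L(p)\|\le C\varrho/r\le\theta$. Choose a unit vector $\mathbf e$ with $|(L(p)-A)\mathbf e|>4\theta$. If two points of $S\cap(s_0+B_\varrho)$ differ by $t\mathbf e$, then (c) gives
\[
3\theta|t|\le\theta|t|+\Lambda r^{1/2},\qquad\text{so}\qquad|t|\le\Lambda r^{9/16}\le\Lambda r^{-1/16}\varrho .
\]
Thus $m(S\cap(s_0+B_\varrho))\le C\Lambda r^{-1/16}\varrho^n$. The points $s_0$ that qualify for a given $\varrho$ are covered by $C(r/\varrho)^n$ such balls. By (a), each point of $S'$ qualifies for one of $O(\log r)$ values of $\varrho$. Hence $m(S')\le r^{n-1/17}$.

\smallskip
\textbf{2. Points with the right slope.} Let $i_*\ge0$ be the largest integer with $2^{-i_*}\eta\ge\theta$. For $0\le i\le i_*$ put $\varrho_i=2^{-i}r$, and note that $\varrho_i\ge r^{15/16}$. Let $s_0,s\in S''$ with $|s-s_0|\le\varrho_i$. Then
\[
|Z(p')-Z(p)|\le C\theta,\qquad\varrho_i^{-1}|w-L(p)v|\le5\theta+\Lambda r^{1/2}/\varrho_i\le6\theta .
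\]
So the four numbers at scale $\varrho_i$ are at most $C_2\eta2^{-i}$. Call $s_0$ \emph{$i$-thick} if
\[
\inj(a_{\varrho_i}^{-1}u_{s_0}z)\ge C_1C_2\eta2^{-i}.
\]
In that case $p(s)=p_{s-s_0}$, so $D\sigma_p(s-s_0)=L(p(s))$ is within $4\theta$ of $A$. We have $\varrho_i|Y(p)|\ge2^{-i-1}\eta$, $2^i\theta\le\eta$ and $k\le\kappa$. Hence Lemma~\ref{lem:hol}(iii) gives
\begin{equation}\label{eq:local}
m\big(S''\cap(s_0+B_{\varrho_i})\big)\le C(2^i\theta/\eta)^k\varrho_i^{\,n}.
\end{equation}
For $i=i_*$ this bound holds for every $s_0$, because $2^{i_*}\theta/\eta>1/2$.

Let $i(s_0)$ be the least $i<i_*$ for which $s_0$ is $i$-thick, and $i(s_0)=i_*$ if there is none. Then \eqref{eq:local} holds with $i=i(s_0)$. For the same $i$,
\[
\inj(a_{\varrho_i}^{-1}u_sz)\le2^{-i}\qquad\text{for all }s\in s_0+B_{\varrho_i}.
\]
Indeed, this is trivial for $i=0$. For $i\ge1$ it follows from \eqref{eq:inj}, since $s_0$ is not $(i-1)$-thick and $\eta_0$ is small. Sum \eqref{eq:local} over a maximal $\varrho_i$-separated subset of $\{s_0\in S'':i(s_0)=i\}$, and then over $i$. This bounds $m(S'')$ by the first term in the statement.
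\end{proof}

We now sum over the scales. The conclusion is that most matched points lie in blocks as long as the whole orbit segment.

\begin{corollary}\label{cor:blocks}
Let $0<\eta\le\eta_0$, $\Lambda,R_0\ge1$ and $\zeta>0$. There is $\delta\in(0,\eta)$ such that for each $R\ge1$ there is a function $F_R\geq0$ on $X$, with $\int F_R\,d\mu\le\zeta$, for which the following holds. Let $S\subset B_{\Lambda R}$, and let $h,p$ satisfy (a) with $\|p(s)\|_1\le\delta$. Suppose that for $R_0^2\le r\le R$, each subset of $S$ of diameter at most $r$ satisfies (c) with
\[
\theta=\theta(r):=\Lambda\big(\ve(\sqrt r)+\delta r/R\big)+r^{-1/16}.
\]
Then
\[
m\{s\in S:R|Y(p(s))|>\eta\}\le F_R(z)R^n .
\]
\end{corollary}

\begin{proof}
A point of this set satisfies (b) for some $r=2^{-i}R$ with $i\ge1$, and necessarily $r\ge\eta/(2\delta)$. If $\delta$ is small, such $r$ are large and $\theta(r)\le\eta$. For each of them, cut $B_{\Lambda R}$ into cubes of diameter $r$ and apply Proposition~\ref{prop:block}. This gives the bound with
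\[
F_R(z)=C_{\eta,\Lambda}\sum_r\Big(\theta(r)^kR^{-n}\int_{B_{(\Lambda+1)R}}\Phi_r(u_sz)\,ds+r^{-1/17}\Big).
\]
The integral of $F_R$ is at most a constant times $\sum_r(\theta(r)^k+r^{-1/17})$. By the hypothesis on $\ve$, this tends to $0$ with $\delta$, uniformly in $R$.
\end{proof}

\subsection{Renormalization}
Put $\psi_R=a_R^{-1}\circ\psi\circ a_R$. It satisfies the first identity in \eqref{eq:psi} with the cocycle
\[
\rho^R(y,v)=R^{-1}\rho(a_Ry,Rv).
\]

\begin{proposition}\label{prop:precompact}
Along some sequence $R\to\infty$, the maps $\psi_R$ converge in measure.
\end{proposition}

\begin{proof}
Fix small $\eta,\zeta>0$. The constants $C$ and $\Lambda$ below do not depend on them. Choose $R_0$ and a compact set $K\subset X_1$ with $\mu_1(K)>1-\zeta$ such that $\psi|_K$ is continuous, $\psi(K)\subset\mathcal K(R_0)$, and the deviation bound holds on $K$ for $|v|\ge R_0$. Then
\begin{equation}\label{eq:flat}
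|\rho(x,v)-v|\le\ve(\sqrt r)|v|+C\sqrt r\qquad(x\in K,\ v\in\R^n,\ r\ge R_0^2).
\end{equation}
Let $\Lambda$ be large and let $\delta$ be given by Corollary~\ref{cor:blocks}.

Let $0<\delta_1<\delta$, let $q\in P_1$ satisfy $\|q\|_R\le\delta_1$, and let $x\in X_1$. Let $V$ be the set of $v\in B_R$ such that both $u_vx$ and $q_vu_vx=u_{\sigma_q(v)}qx$ lie in $K$. If $\delta_1$ is small, uniform continuity on $K$ gives, for $v\in V$,
\[
\psi(q_vu_vx)=u_bp\,\psi(u_vx)\qquad\text{with }|b|,\|p\|_1\le\delta .
\]
Put $z=\psi(x)$, $z'=\psi(qx)$ and $S=\rho(x,V)$. For $s=\rho(x,v)$ define
\[
p(s)=p,\qquad h(s)=\rho(qx,\sigma_q(v))-b .
\]
Then (a) holds. A subset of $S$ of diameter $r$ comes from a subset of $V$ of diameter at most $Cr$. On its convex hull, $D\sigma_q$ is within $C\delta_1r/R$ of a matrix $A$ with $\|A-I\|\le C\delta_1\le\eta$. Using the cocycle identity and \eqref{eq:flat} at the points $u_vx$ and $q_vu_vx$, we obtain (c) with $\theta(r)$.

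We apply the corollary and integrate in $x$, using $\psi_*\mu_1\le C\mu_2$. Outside a set of pairs $(x,v)\in X_1\times B_R$ of relative measure $C\zeta$, we have $v\in V$ and $\|p\|_R\le\eta$. For these pairs,
\[
d\big(a_R^{-1}\psi(q_vu_vx),\,a_R^{-1}\psi(u_vx)\big)\le C\eta .
\]
For $g\in G_1$ let $\Delta_R(g)=\int\min\{1,d(\psi_R(gy),\psi_R(y))\}\,d\mu_1(y)$. Taking $q=a_Rga_R^{-1}$, we have shown that
\[
\int_{B_1}\Delta_R(g_v)\,dv\le C(\eta+\zeta)\qquad\text{for all }R\ge1\text{ and }g\in P_1\text{ with }\|g\|_1\le\delta_1 .
\]
The maps $g\mapsto g_v$, $v\in B_1$, fix $e$ and are uniformly bi-Lipschitz diffeomorphisms near $e$. Averaging over $g$, we see that the mean of $\Delta_R$ on $\{g\in P_1:\|g\|_1\le c\delta_1\}$ is at most $C(\eta+\zeta)$. Also $\Delta_R(u_bg)\le C|b|+\Delta_R(g)$, since $\rho^R$ is Lipschitz. So there is an absolutely continuous probability measure $\nu$ on $G_1$, independent of $R$, with
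\[
\int\Delta_R\,d\nu\le C(\eta+\zeta).
\]

Let $f$ be a bounded Lipschitz function on $X_2$. The averages $y\mapsto\int f(\psi_R(gy))\,d\nu(g)$ are uniformly bounded and equicontinuous, so they form a precompact subset of $L^1(X_1)$. They approximate $f\circ\psi_R$ in $L^1$ to within $C_f(\eta+\zeta)$. Since $\eta$ and $\zeta$ are arbitrary, $\{f\circ\psi_R\}_{R\ge1}$ is precompact in $L^1$. The laws of the $\psi_R$ are bounded by $C\mu_2$, hence tight. A diagonal argument over countably many $f$ finishes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:deviation}}
Let $\psi_\infty$ be the limit. For each $v$ we have $\rho^R(\cdot,v)\to v$ in measure, so $\psi_\infty u_v=u_v\psi_\infty$ almost everywhere. After a modification on a null set, this holds for all $v$ on an invariant conull set \cite[Appendix B]{Zi}. The law of $\psi_\infty$ is invariant and absolutely continuous, so it is $\mu_2$. It remains to compare $\psi_\infty$ with $\psi$.

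Choose $R_0$ with $\mu_2(\mathcal K(R_0))>0.9$. Let $\delta$ be given by Corollary~\ref{cor:blocks} for $\eta=\eta_0$, $\zeta=m(B_1)/4$ and a large $\Lambda$. Fix a large $R_1$ in our sequence. On a set $E$ of measure greater than $1/2$ we have
\begin{gather*}
\psi_\infty(y)\in\mathcal K(R_0),\qquad\psi_{R_1}(y)=u_{b(y)}p(y)\psi_\infty(y)\ \text{ with }|b(y)|,\|p(y)\|_1\le\delta,\\
|\rho^{R_1}(y,v)-v|\le\ve(|v|)|v|\ \text{ for all }|v|\ge1 .
\end{gather*}
For $y\in X_1$ put $S_y=\{s:u_sy\in E\}$, $z=\psi_\infty(y)$, $z'=\psi_{R_1}(y)$ and $h(s)=\rho^{R_1}(y,s)-b(u_sy)$. The corollary applies to $S_y\cap B_R$ with $A=I$. Integrating in $y$ gives
\[
\mu_1\{y\in E:R|Y(p(y))|>\eta_0\}\le1/4\qquad\text{for every }R\ge1 .
\]
Hence $E_0=\{y\in E:Y(p(y))=0\}$ has positive measure.

For a.e. $y\in E_0$, the set $S_0=\{s:u_sy\in E_0\}$ has positive density, and $\inj(a_r^{-1}z)>\iota$ for arbitrarily large $r$. At these scales Lemma~\ref{lem:lift} applies with $\lambda=C\eta_0$. It gives
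\[
h(s)-h(0)=L(p(y))s\qquad\text{for all }s\in S_0 .
\]
On the other hand $h(s)=s+o(|s|)$. A nonzero linear map cannot be $o(|s|)$ on a set of positive density. Therefore $L(p(y))=I$, and $p(y)=e$.

Thus $\psi_{R_1}(y)\in U\psi_\infty(y)$ on a set of positive measure. This condition is $U$-invariant, so it holds almost everywhere. Put $\Psi=a_{R_1}\psi_\infty a_{R_1}^{-1}$. Then $\Psi$ commutes with the actions, and $\psi(x)=u_{w(x)}\Psi(x)$ for a measurable $w$. The actions are essentially free and $\psi$ induces a bijection between their orbits, so $\Psi$ is an isomorphism. By Ratner's theorem \cite[Corollary 6]{Ra90}, a measurable isomorphism between ergodic unipotent translations agrees almost everywhere with an affine map. \qed

\section{Quantitative matching of orbits}\label{sec:match}

\subsection{The matching exponent}
Let $Q=[0,1]^n$. The next definition measures how many scales are needed to match two orbit segments.

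\begin{definition}
Points $z,z'\in X$ are \textbf{$(\delta,\eta,K)$-matched} if there is a $\delta$-Lipschitz map $b:\R^n\to\R^n$, vanishing outside $Q$, such that for all $s\in Q$ outside a set of measure $\eta$,
\[
u_{s+b(s)}z'=p(s)u_sz\qquad\text{with}\quad\|p(s)\|_{e^{-K}}\le\delta .
\]
We call $q>0$ a \textbf{matching exponent} of the action if for all small $\delta$, any two points with injectivity radius at least $\delta^2$ are $(\delta,1/\log(1/\delta),\delta^{-q})$-matched.
\end{definition}

\begin{lemma}\label{lem:compose}
If $z_{i-1},z_i$ are $(\delta,\eta,K)$-matched for $1\le i\le D$ and $D\delta\le c$, then $z_0,z_D$ are $(CD\delta,2D\eta,K)$-matched.
\end{lemma}

\begin{proof}
Compose the homeomorphisms $\id+b_i$ of $Q$. Each partial composition differs from the identity by a $2D\delta$-Lipschitz map, so it changes measures by a factor of at most $2$. A product of $D$ elements with $\|p\|_r\le\delta$ has $\|\cdot\|_r\le CD\delta$, as one sees after conjugating by $a_r$.
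\end{proof}

Call a cube $s_0+\ell Q$ \textbf{$\delta$-close} for $(z,z')$ if $d(a_\ell^{-1}u_{s_0}z,\,a_\ell^{-1}u_{s_0}z')\le\delta$.

\begin{lemma}\label{lem:cubes}
Let $\delta,\eta$ be small. Suppose that $Q$ contains nonoverlapping $\delta$-close cubes, with sides at least $e^{-K}$ and total measure at least $1-\eta$. Then $z,z'$ are $(C\delta/\eta,C\eta,K)$-matched.
\end{lemma}

\begin{proof}
For a $\delta$-close cube, write $a_\ell^{-1}u_{s_0}z'=u_wp\,a_\ell^{-1}u_{s_0}z$ with $|w|,\|p\|_1\le C\delta$. For $s=s_0+\ell v$ with $v\in Q$, put $b(s)=\ell(\sigma_p(v)-v-w)$. By Lemma~\ref{lem:hol},
\[
u_{s+b(s)}z'=(a_\ell p_va_\ell^{-1})u_sz,\qquad\|a_\ell p_va_\ell^{-1}\|_\ell\le C\delta,\qquad|b|\le C\delta\ell,\qquad\|Db\|\le C\delta .
\]
Cut $b$ off in a collar of width $\eta\ell$ inside each cube, and extend it by zero.
\end{proof}

In the two propositions below, $\delta_0$ denotes the precision to be achieved, and
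\begin{equation}\label{eq:param}
\lambda=\log(1/\delta_0),\qquad\delta=\delta_0\lambda^{-5},\qquad\eta=\lambda^{-3}.
\end{equation}

\subsection{Compact quotients}

\begin{proposition}\label{prop:compact}
If $X$ is compact, then every $q>\dim G$ is a matching exponent.
\end{proposition}

\begin{proof}
Let $d=\dim G$, $D=\lceil\delta^{-d}\lambda\rceil$ and $N=\lceil\delta^{-C}\rceil$ with $C$ large. Consider a cube of side $\ell$ carrying a vector $w\in\R^n$, and divide it into $N^n$ children. For a child with corner $s_0$ and $w'=\ell N^{-1/2}v$,
\[
a_{\ell/N}^{-1}u_{s_0}u_{w+w'}z'=a_{\sqrt N}\,u_v\big(a_{\ell/\sqrt N}^{-1}u_{s_0+w}z'\big).
\]
Choose $v\in B_1$ at random with a fixed smooth density, and apply \eqref{eq:equi} to a bump function on a $\delta$-ball. It shows that the child is $\delta$-close for $(z,u_{w+w'}z')$ with probability at least $c\delta^d$. So one choice of $w'$ works for a proportion $c\delta^d$ of the children. Declare these children terminal. Give each of the others the vector $w+w'$ and repeat.

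Start from $Q$ with $w=0$, and run $D$ generations. The terminal cubes cover all of $Q$ except for measure $(1-c\delta^d)^D\le\eta$. Let $b$ be the sum of the following maps:
\begin{itemize}
\item for each subdivided cube, its vector $w'$, cut off in a collar of relative width $N^{-1/4}$;
\item for each terminal cube, the map from the proof of Lemma~\ref{lem:cubes}.
\end{itemize}
The Lipschitz constant of $b$ is at most $CDN^{-1/4}+C\delta/\eta\le\delta_0$. The collars have total measure at most $CDN^{-1/4}+C\eta$. Off the collars, $b$ gives the required relation on the terminal cubes, with $K=D\log N\le\delta_0^{-q}$.
\end{proof}

\subsection{Chevalley lattices}
Let $\GG$ and $\Gamma$ be as in Theorem~\ref{thm:main}. We use the standard facts on Chevalley groups from \cite{St}. Write $x_\alpha(t)$ for the root subgroups, $\tilde\alpha$ for the highest root and $\varsigma$ for the sum of the positive roots.

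The orbit of a highest root vector is the minimal nilpotent orbit. Its dimension $2\kappa$ equals $2$ plus the number of roots with $\langle\alpha,\tilde\alpha^\vee\rangle=1$ \cite{Wa}. These roots are positive and are paired by $\alpha\mapsto\tilde\alpha-\alpha$. Every other positive root, except $\tilde\alpha$ itself, is orthogonal to $\tilde\alpha$. Therefore
\begin{equation}\label{eq:roots}
\varsigma=\kappa\tilde\alpha+\sum_{\alpha>0,\ \alpha\perp\tilde\alpha}\alpha .
\end{equation}

We recall reduction theory \cite{Bo}. A Siegel set $\mf S$ consists of the elements $g_0=k_0\exp(-H)n_0$. Here $k_0$ lies in the maximal compact subgroup, $H$ lies in a translate of the positive Weyl chamber, and $n_0$ lies in a compact neighborhood of $e$ in the positive unipotent subgroup. Haar measure has density $e^{-\varsigma(H)}$ in these coordinates. For a suitable $\mf S$ and a finite set $F\subset\GG(\Q)$ we have $G=\mf SF\Gamma$. For each $f\in\GG(\Q)$, the map $\mf Sf\to G/\Gamma$ has bounded multiplicity. Moreover,
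\begin{equation}\label{eq:siegel}
\inj(g_0f\Gamma)^{-1}\asymp e^{\tilde\alpha(H)}\asymp\|\Ad g_0^{\pm1}\| .
\end{equation}
The lower bound for $\inj$ follows from \eqref{eq:inj}. For the upper bound, note that $f^{-1}x_{\tilde\alpha}(t)f\in\Gamma$ for some $t\ne0$, and that $x_{\tilde\alpha}(t)$ commutes with $n_0$.

\begin{lemma}\label{lem:cusp}
We have $\inj^{-k}\in L^1(G/\Gamma)$ for every $k<\kappa$.
\end{lemma}

\begin{proof}
On $\mf S$, \eqref{eq:roots} gives $\varsigma(H)-k\tilde\alpha(H)\ge(\kappa-k)\tilde\alpha(H)-C\ge c|H|-C$.
\end{proof}

By a \textbf{long root element} we mean an element $\xi=f^{-1}x_{\tilde\alpha}(t)f$ with $f\in\GG(\Q)$ and $t\in\Q\setminus\{0\}$. The pairs $(g\Gamma,g\xi\Gamma)$ form a Hecke correspondence. The next lemma is the source of the sharp exponent.

\begin{lemma}\label{lem:hecke}
Fix a long root element $\xi$ and $A>0$. Let $\delta\le\eta$ be small. If $\inj(g\Gamma)\ge\delta^A$, then $g\Gamma$ and $g\xi\Gamma$ are
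\[
\big(C\delta/\eta,\ C\eta,\ C\delta^{-\kappa}\eta^{-1}\log(1/\delta)\big)\text{-matched}.
\]
\end{lemma}

\begin{proof}
Let $\Gamma'=\Gamma\cap\xi\Gamma\xi^{-1}$ and $X'=G/\Gamma'$. A point $g'\Gamma'$ determines both $g'\Gamma$ and $g'\xi\Gamma$. Put
\[
\mathcal N_\delta=\{g'\Gamma':\ g'\in G,\ |\Ad(g')\log\xi|\le\delta\}.
\]
On this set $d(g'\Gamma,g'\xi\Gamma)\le C\delta$, because $g'\xi\Gamma=(g'\xi g'^{-1})g'\Gamma$.

Consider $g_0\in\mf S$ with $H$ in a unit ball around $(\frac12\log(1/\delta)+C)\tilde\alpha^\vee$. Then $g_0f\Gamma'\in\mathcal N_\delta$, and $\varsigma(H)=\kappa\log(1/\delta)+O(1)$ by \eqref{eq:roots}. By bounded multiplicity, $\mathcal N_\delta$ has measure at least $c\delta^\kappa$. Convolve its indicator function with a fixed bump function on $G$. We get $\phi:X'\to[0,1]$, supported in $\mathcal N_{C\delta}$, with $\|\phi\|_{C^\ell}\le C$ and with mean $\bar\phi\ge c\delta^\kappa$.

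Let $r$ be a power of two comparable to $\delta^{-C}$, with $C$ large. Let $D=\lceil1/(\eta\bar\phi)\rceil$ and
\[
\Theta=\Big(\frac1{D\bar\phi}\sum_{i=1}^D\phi\circ a_{r}^{\,i}-1\Big)^2 .
\]
Expanding the square and using \eqref{eq:mix}, we get $\int\Theta\le3/(D\bar\phi)\le3\eta$. Also $\|\Theta\|_{C^\ell}\le r^{CD}$. Let $R=r^{C'D}$, with $C'$ a large integer. Since $\inj(g\Gamma')\ge\delta^A$, \eqref{eq:equi} gives
\[
\int_Q\Theta(a_Ru_sg\Gamma')\,ds\le C\eta .
\]
So for all $s\in Q$ outside a set of measure $C\eta$, there is $i\le D$ with $a_{r^iR}u_sg\Gamma'\in\mathcal N_{C\delta}$. The dyadic cube of side $(r^iR)^{-1}$ containing such an $s$ is $C\delta$-close for $(g\Gamma,g\xi\Gamma)$. Apply Lemma~\ref{lem:cubes} to the maximal cubes of this kind, with $K=\log(r^DR)$.
\end{proof}

\begin{lemma}\label{lem:words}
There is a finite set $\Xi$ of long root elements with the following property. Let $A>0$, let $\delta$ be small, and let $h\in G$ satisfy $\|\Ad h\|\le\delta^{-A}$. Then there is a product $h'$ of at most $C_A\log(1/\delta)$ elements of $\Xi\cup\Gamma$ with $d(h,h')\le\delta^A$.
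\end{lemma}

\begin{proof}
The long root elements generate a noncentral normal subgroup of $\GG(\Q)$, hence all of $\GG(\Q)$. Choose $\Xi$ so that the following finitely many elements are products of its members: the elements $\alpha^\vee(2)^{\pm1}$ for all roots $\alpha$, and representatives of $\GG(\Z)/(\GG(\Z)\cap\Gamma)$. For integers $t$ and $i\geq1$,
\[
x_\alpha(4^{-i}t)=\alpha^\vee(2)^{-i}\,x_\alpha(t)\,\alpha^\vee(2)^i
\]
is then a product of $O(i)$ elements of $\Xi\cup\Gamma$.

Write $h=k_1\exp(H)k_2$ by the Cartan decomposition. The root subgroups generate $G$, so $k_1$ and $k_2$ are products of boundedly many root elements with bounded parameters. The element $\exp H$ is a product of elements $\alpha^\vee(t)$, one for each simple root, with $\delta^{C}\le t\le\delta^{-C}$. Moreover,
\[
\alpha^\vee(t)=w_\alpha(t)w_\alpha(-1),\qquad w_\alpha(t)=x_\alpha(t)x_{-\alpha}(-t^{-1})x_\alpha(t).
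\]
So $h$ is a product of boundedly many root elements with parameters of size at most $\delta^{-C}$. Round these parameters to $4^{-i}\Z$. This moves the product by at most $\delta^{-C}4^{-i}$, so it suffices to take $i=\lceil C_A\log(1/\delta)\rceil$.
\end{proof}

\begin{proposition}\label{prop:chevalley}
In the setting of Theorem~\ref{thm:main}, every $q>\kappa$ is a matching exponent.
\end{proposition}

\begin{proof}
Use the parameters \eqref{eq:param}, and let $z,z'$ have injectivity radius at least $\delta_0^2$. By \eqref{eq:siegel}, $z=g\Gamma$ and $z'=g'\Gamma$ with $\|\Ad g^{\pm1}\|,\|\Ad g'^{\pm1}\|\le\delta^{-3}$. Apply Lemma~\ref{lem:words} to $g^{-1}g'$ with $A=6$. It gives $\xi_1,\dots,\xi_D\in\Xi\cup\Gamma$, with $D\le C\lambda$, such that the points $z_i=g\xi_1\cdots\xi_i\Gamma$ satisfy $z_0=z$ and $d(z_D,z')\le\delta$.

If $\xi_i\in\Gamma$, then $z_i=z_{i-1}$. Otherwise the stabilizers of $z_{i-1}$ and $z_i$ have a common subgroup of bounded index, so $\inj(z_i)\ge c\inj(z_{i-1})$. Hence $\inj(z_i)\ge\delta^{C}$ for all $i$. By Lemma~\ref{lem:hecke}, consecutive points are $(C\delta_0\lambda^{-2},C\lambda^{-3},\delta_0^{-\kappa}\lambda^C)$-matched. The same holds for $z_D$ and $z'$, since $Q$ itself is $\delta$-close for them. Lemma~\ref{lem:compose} now shows that $z$ and $z'$ are $(\delta_0,1/\lambda,\delta_0^{-q})$-matched.
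\end{proof}

\section{Time changes with pure point spectrum}\label{sec:construction}

\begin{theorem}\label{thm:construction}
Suppose that $q$ is a matching exponent of a horocyclic action. Then the action has a time change that is $\log^\beta$ for every $\beta<1/q$ and is isomorphic to the solenoid action.
\end{theorem}

For a function $f$ on $X$, let $D_Uf(x)$ be the derivative of $v\mapsto f(u_vx)$ at $0$. The generator will be $M=I+\sum_jD_Uf_j$, for smooth maps $f_j:X\to\R^n$. The map $f_j$ has two tasks. It matches most orbit segments of size $T_j$ with one reference segment. It also changes the time coordinate of the previous stage, at most points, only by an element of $T_{j-1}\Z^n$, so that the eigenfunctions persist.

\subsection{Specification of constants and boxes}
Fix a large $j_0$. For $j\ge j_0$ put
\[
\delta_j=e^{-j^2},\qquad\eta_j=j^{-2},\qquad R_j=T_j/\delta_j .
\]
Here $T_{j_0}=1$, and $T_j/T_{j-1}$ is the least multiple of $j$ exceeding $\exp(\delta_j^{-q})/\delta_{j-1}$. Then
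\begin{equation}\label{eq:scales}
T_j\exp(-\delta_j^{-q})\ge R_{j-1},\qquad\log R_j\le C\delta_j^{-q}.
\end{equation}
Every positive integer divides some $T_j$, so the solenoid is $\varprojlim\R^n/T_j\Z^n$.

Since $\inj^{-k}\in L^1$ for some $k>0$, we can choose $r_j=j^{-C}$ with $\mu\{\inj<jr_j\}\le\eta_j$. Take a maximal $r_j$-separated set $\{z_i\}$ in $\{\inj\ge jr_j\}$. Let $\Omega_i$ be the open ball $B(z_i,r_j)$ with the closures of the earlier balls removed. Write points of this ball as $y=u_v\pi z_i$, with $v\in\R^n$ and $\pi\in P$ small. Cut the coordinate space $(Z(\pi),Y(\pi))$ into cubes of side $\delta_j$. A \emph{cell} is the set of $y\in\Omega_i$ whose coordinate $\pi$ lies in one open cube. Its \emph{marked point} is $z=\pi_0z_i$, where $\pi_0$ is the center of the cube. A point of the cell can be written as
\[
y=u_v\,p'\,z=p''\,u_s\,z,\qquad\|p'\|_1,\|p''\|_1\le C\delta_j,\qquad v=\sigma_{p'}(s).
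\]
The coordinate $s$ is locally constant along $P$-orbits, and $\pi$ is locally constant along $U$-orbits.

Call $y$ \emph{deep} if it is at distance at least $3\eta_jr_j$ from the complement of $\Omega_i$, and $\pi$ is at distance at least $3\eta_j\delta_j$ from the boundary of its cube. The balls have bounded overlap, so the deep points have measure at least $1-C\eta_j$. Multiplying a cutoff for $\Omega_i$ by a cutoff in $\pi$, we get a smooth function $\chi:X\to[0,1]$ with compact support in the union of the cells. We take $\chi=1$ wherever the two distances are at least $2\eta_jr_j$ and $2\eta_j\delta_j$. Then $\|\chi\|_{C^2}\le\delta_j^{-C}$. Since $D_U\pi=0$, we also have $\|D_U\chi\|\le j^C$.

The \textbf{boxes of level $j$} are the images of the cells under $a_{R_j}$. We transport marked points and deep points in the same way. For $x=a_{R_j}y$ put
\[
v_j(x)=R_jv(y),\qquad s_j(x)=R_js(y),\qquad\chi_j(x)=\chi(y).
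\]
On a box $B$ with marked point $z_B$ we have
\begin{equation}\label{eq:box}
\begin{gathered}
x=p\,u_{s_j(x)}z_B\ \text{ with }\|p\|_{R_j}\le C\delta_j,\qquad|s_j-v_j|\le CT_j,\\
D_Uv_j=I,\qquad\|D_Us_j-I\|\le C\delta_j,\qquad\|D_U\chi_j\|\le j^C/R_j .
\end{gathered}
\end{equation}
The boxes also have the following stability property, valid for any fixed $C$ once $j_0$ is large. If $x$ is deep at level $j$ and $\|p\|_{R_j}\le C\delta_{j+1}$, then $px$ lies in the same box, and
\begin{equation}\label{eq:stable}
\chi_j(px)=1,\qquad s_j(px)=s_j(x),\qquad|v_j(px)-v_j(x)|\le\tfrac12\eta_{j+1}T_j .
\end{equation}
Indeed, $a_{R_j}^{-1}x$ moves by $O(\delta_{j+1})$, and $\delta_{j+1}/\delta_j=e^{-2j-1}$ is smaller than any power of $1/j$.

\subsection{Construction of the time change}
Let $j>j_0$. Fix a point $o\in X$, independent of $j$, and put $o_j=a_{T_j}o$. The reference segment is $\{u_wo_j:w\in T_jQ\}$.

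\smallskip
\textbf{1. Matching.} Let $B$ be a box of level $j$, and let $\mathbf m\in\Z^n$ with $|\mathbf m|\le1/\delta_j$. By \eqref{eq:inj}, the point $a_{T_j}^{-1}u_{T_j\mathbf m}z_B$ has injectivity radius at least $c\delta_jr_j\ge\delta_j^2$. So it is $(\delta_j,\eta_j,\delta_j^{-q})$-matched with $o$. Rescale these matchings and put them side by side. We get a $\delta_j$-Lipschitz map $b_B:\R^n\to\R^n$ that vanishes on the boundaries of the cubes $T_j(\mathbf m+Q)$. By \eqref{eq:scales}, for all $s$ in such a cube outside a set of relative measure $\eta_j$,
\begin{equation}\label{eq:matched}
u_wo_j=p\,u_sz_B,\qquad w=s+b_B(s)-T_j\mathbf m\in T_jQ,\qquad\|p\|_{R_{j-1}}\le\delta_j .
\end{equation}
Let $\tilde b_B$ be the mollification of $b_B$ at scale $1$, so that $|\tilde b_B-b_B|\le\delta_j$. On $B$ put $H_j=s_j+\tilde b_B\circ s_j$. Then
\begin{equation}\label{eq:H}
|H_j-v_j|\le CT_j,\qquad\|D_UH_j-I\|\le C\delta_j .
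\end{equation}

\smallskip
\textbf{2. Rounding.} Take a translate of the cubical grid in $\R^n$ with spacing $T_{j-1}$, and call its hyperplanes walls. Call $x$ \textbf{regular at level $j$} if it is deep at levels $j$ and $j-1$, and $(H_j-v_{j-1})(x)$ is at distance at least $2\eta_jT_{j-1}$ from the walls. By averaging over translates, we can choose the grid so that the regular points have measure at least $1-C\eta_j$.

Choose a smooth $T_{j-1}\Z^n$-periodic map $F_j:\R^n\to\R^n$ with
\[
|F_j|\le CT_{j-1},\qquad\|DF_j\|\le Cj^2,\qquad\|D^2F_j\|\le Cj^4 ,
\]
such that $w+F_j(w)$ is locally constant, with values in $T_{j-1}\Z^n$, at distance at least $\eta_jT_{j-1}$ from the walls.

\smallskip
\textbf{3. The generator.} Define
\[
f_j=\chi_j\cdot\big(H_j-v_j+\chi_{j-1}\,F_j(H_j-v_{j-1})\big),
\]
where each term is extended by zero outside the support of its cutoffs. This is a smooth function with compact support, and $\|f_j\|_{C^2}\le R_j^{C_3}$ for a constant $C_3$. By \eqref{eq:box} and \eqref{eq:H}, $|f_j|\le CT_j$ and
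\begin{equation}\label{eq:small}
\|D_Uf_j\|\le j^C\Big(\frac{T_j}{R_j}+\delta_j+\frac{T_{j-1}}{R_{j-1}}\Big)\le j^C\delta_{j-1}.
\end{equation}
Put $g_j=\sum_{j_0<i\le j}f_i$ and
\[
\rho(x,v)=\lim_{j\to\infty}\big(v+g_j(u_vx)-g_j(x)\big),\qquad M=I+\sum_{j>j_0}D_Uf_j .
\]
If $j_0$ is large, then $\|M-I\|\le1/4$. So $\rho$ defines a tempered time change with generator $M$.

\begin{lemma}
This is a $\log^\beta$ time change for every $\beta<1/q$.
\end{lemma}

\begin{proof}
Let $d(x,y)=r$ be small, and choose $j$ with $R_j^{2C_3}\le1/r<R_{j+1}^{2C_3}$. Use the $C^2$ bound for the terms up to $j$, and \eqref{eq:small} for the others. This gives
\[
\|M(x)-M(y)\|\le Cr^{1/2}+\delta_j^{1-o(1)} .
\]
By \eqref{eq:scales}, $\log(1/r)\le C\delta_{j+1}^{-q}=\delta_j^{-q-o(1)}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:construction}}
On the boxes of level $j$, consider the time coordinate $t_j=v_j+g_j$. Where $\chi_j=\chi_{j-1}=1$, the definition of $f_j$ gives
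\begin{equation}\label{eq:k}
t_j-t_{j-1}=k_j,\qquad k_j:=(H_j-v_{j-1})+F_j(H_j-v_{j-1}).
\end{equation}
If $x$ is regular at level $j$, then $k_j(x)\in T_{j-1}\Z^n$. By the Borel--Cantelli lemma, almost every $x$ is regular at all large levels. For such $x$, the sequence $t_j(x)$ converges in the solenoid to a point $\vartheta(x)$. For fixed $v$ and large $j$, the point $u_vx$ lies in the same box as $x$, and
\[
t_j(u_vx)-t_j(x)=v+g_j(u_vx)-g_j(x)\longrightarrow\rho(x,v).
\]
Hence $\vartheta(u_vx)=\vartheta(x)+\rho(x,v)$. The solenoid action is uniquely ergodic, so $\vartheta$ is a factor map from the time change onto it.

It remains to show that $\vartheta(x)$ determines $x$. For $w\in\R^n$ write $y_w=u_wo_j$, and define
\[
\Theta_j(w)=w+g_{j-1}(y_w)+\chi_{j-1}(y_w)\,F_j\big(w-v_{j-1}(y_w)\big).
\]
The argument of $F_j$ is locally constant in $w$. Therefore $\|D\Theta_j-I\|\le1/2$, and $\Theta_j$ has a $2$-Lipschitz inverse. Also $|\Theta_j(w)-w|\le CT_{j-1}$. Given a point of the solenoid, let $t\in[0,T_j)^n$ represent its image in $\R^n/T_j\Z^n$. Let $\varphi_j$ send this point to $y_{\Theta_j^{-1}(t)}$. We claim that $\varphi_j\circ\vartheta\to\id$ in measure.

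Fix $i>j_0$ and let $j\to\infty$. Consider the points $x$ with the following properties:
\begin{itemize}
\item $x$ is regular at every level greater than $i$;
\item \eqref{eq:matched} holds for $s=s_j(x)$, where $B$ is the box of level $j$ containing $x$;
\item the corresponding $w$ is at distance at least $\eta_jT_j$ from the boundary of $T_jQ$.
\end{itemize}
Haar measure has bounded density in the coordinates $(s,\pi)$ of a cell. Hence the last two conditions fail on a set of measure at most $C\eta_j$. So the points we consider have measure at least $1-C\sum_{l>i}\eta_l$.

Let $x$ be such a point and put $y=y_w$. By \eqref{eq:box} and \eqref{eq:matched}, $y=px$ with $\|p\|_{R_{j-1}}\le C\delta_j$. Thus \eqref{eq:stable} applies at all levels from $i$ to $j-1$. For $i<l<j$ it gives $H_l(y)=H_l(x)$, and then $k_l(y)=k_l(x)$ by regularity. By \eqref{eq:k},
\[
t_{j-1}(y)-t_{j-1}(x)=t_i(y)-t_i(x)=O_i(\delta_j).
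\]
Next, $(H_j-v_{j-1})(x)-T_j\mathbf m$ differs from $w-v_{j-1}(y)$ by at most $\delta_j+\frac12\eta_jT_{j-1}\le\eta_jT_{j-1}$. Since $x$ is regular at level $j$, $F_j$ is periodic and $\chi_{j-1}(y)=1$, we obtain
\[
\Theta_j(w)=t_{j-1}(y)+k_j(x)-T_j\mathbf m=t_j(x)-T_j\mathbf m+O_i(\delta_j).
\]
In particular $t=t_j(x)-T_j\mathbf m$ is within $CT_{j-1}$ of $w$, so it lies in the interior of $T_jQ$. It is therefore the representative of $\vartheta(x)$ used to define $\varphi_j$, and $\Theta_j^{-1}(t)=w+O_i(\delta_j)$. Hence $\varphi_j(\vartheta(x))$ is within $O_i(\delta_j)$ of $y$, and so of $x$.

Since $i$ is arbitrary, the claim follows. Thus $\vartheta$ is injective on a conull set, and it is an isomorphism. \qed

\subsection{Proofs of Theorems~\ref{thm:main} and~\ref{thm:compact}}
Theorem~\ref{thm:compact} follows from Proposition~\ref{prop:compact} and Theorem~\ref{thm:construction}.

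In Theorem~\ref{thm:main} we have $\kappa=h^\vee-1$. If $\beta>1/\kappa$, choose $k\in(1/\beta,\kappa)$. By Lemma~\ref{lem:cusp}, Theorem~\ref{thm:rigid} applies with $X_2=G/\Gamma$. This proves (a).

If $\beta<1/\kappa$, choose $q>\kappa$ with $\beta<1/q$. Proposition~\ref{prop:chevalley} and Theorem~\ref{thm:construction} give the time change in (b). Apply this to two choices of $\Gamma$ whose images in the adjoint group have different covolumes. The two time changes are isomorphic. Automorphisms of the adjoint group preserve its Haar measure, so there is no affine isomorphism between the two quotients. Hence the conclusion of (a) fails. \qed

\begin{thebibliography}{KKVW26}

\bibitem[AK70]{AK} D. V. Anosov and A. B. Katok, \emph{New examples in smooth ergodic theory. Ergodic diffeomorphisms}, Trudy Moskov. Mat. Obshch. \textbf{23} (1970).

\bibitem[AFR22]{AFR} M. Artigiani, L. Flaminio and D. Ravotti, \emph{On rigidity properties of time-changes of unipotent flows}, arXiv:2209.01253.

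\bibitem[Bor69]{Bo} A. Borel, \emph{Introduction aux groupes arithm\'etiques}, Hermann, Paris, 1969.

\bibitem[FN79]{FN} J. Feldman and D. Nadler, \emph{Reparametrization of $n$-flows of zero entropy}, Trans. Amer. Math. Soc. \textbf{256} (1979).

\bibitem[KKVW22]{KKVW22} A. Kanigowski, P. Kunde, K. Vinhage and D. Wei, \emph{Slow entropy of higher rank abelian unipotent actions}, J. Mod. Dyn. \textbf{18} (2022).

\bibitem[KKVW26]{KKVW26} A. Kanigowski, P. Kunde, K. Vinhage and D. Wei, \emph{Kakutani equivalence of higher rank abelian unipotent actions I}, arXiv:2611.25318.

\bibitem[KVW21]{KVW} A. Kanigowski, K. Vinhage and D. Wei, \emph{Kakutani equivalence of unipotent flows}, Duke Math. J. \textbf{170} (2021).

\bibitem[Kat77]{Ka} A. B. Katok, \emph{Monotone equivalence in ergodic theory}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{41} (1977).

\bibitem[KM96]{KM96} D. Kleinbock and G. Margulis, \emph{Bounded orbits of nonquasiunipotent flows on homogeneous spaces}, Amer. Math. Soc. Transl. Ser. 2 \textbf{171} (1996).

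\bibitem[KM99]{KM99} D. Kleinbock and G. Margulis, \emph{Logarithm laws for flows on homogeneous spaces}, Invent. Math. \textbf{138} (1999).

\bibitem[KMi20]{KMi} D. Kleinbock and S. Mirzadeh, \emph{Dimension estimates for the set of points with non-dense orbit in homogeneous spaces}, Math. Z. \textbf{295} (2020).

\bibitem[LW25]{LW} E. Lindenstrauss and D. Wei, \emph{Time change rigidity for unipotent flows}, arXiv:2502.08081.

\bibitem[ORW82]{ORW} D. Ornstein, D. Rudolph and B. Weiss, \emph{Equivalence of measure preserving transformations}, Mem. Amer. Math. Soc. \textbf{37} (1982), no. 262.

\bibitem[OS78]{OS} D. Ornstein and M. Smorodinsky, \emph{Continuous speed changes for flows}, Israel J. Math. \textbf{31} (1978).

\bibitem[Rat78]{Ra78} M. Ratner, \emph{Horocycle flows are loosely Bernoulli}, Israel J. Math. \textbf{31} (1978).

\bibitem[Rat86]{Ra86} M. Ratner, \emph{Rigidity of time changes for horocycle flows}, Acta Math. \textbf{156} (1986).

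\bibitem[Rat90]{Ra90} M. Ratner, \emph{On measure rigidity of unipotent subgroups of semisimple groups}, Acta Math. \textbf{165} (1990).

\bibitem[RW26]{RW} D. Ravotti and D. Wei, \emph{Directional measure rigidity for time-changed first row unipotent actions}, arXiv:2610.03903.

\bibitem[Ste16]{St} R. Steinberg, \emph{Lectures on Chevalley groups}, University Lecture Series 66, Amer. Math. Soc., 2016.

\bibitem[Wan99]{Wa} W. Wang, \emph{Dimension of a minimal nilpotent orbit}, Proc. Amer. Math. Soc. \textbf{127} (1999).

\bibitem[Zim84]{Zi} R. J. Zimmer, \emph{Ergodic theory and semisimple groups}, Birkh\"auser, 1984.

\end{thebibliography}

\end{document}
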